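\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The automorphism group of almost every curve\\ over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lema}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\kb}{\overline{k}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\par\smallskip}

\begin{document}
\maketitle

\begin{abstract}
Fix any finite field. We prove that all but an exponentially small proportion of the curves of genus $g$ over it have at most two geometric automorphisms. We also prove that almost all hyperbolic curves over it, ordered by Euler characteristic, have trivial automorphism group. Both results are unconditional, although the number of curves of genus $g$ is not known even to within an exponential factor.
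\end{abstract}

\section{Introduction}

A curve of genus $g>1$ has $O(g^4)$ automorphisms in any characteristic \cite{St}, and the generic curve of genus $g>2$ has only the identity. Over a finite field $\F_q$, Gonz\'alez \cite{Go} gave a criterion that excludes automorphisms of a given prime power order from the point counts of an individual curve, and used it for several modular curves (see \cite{DLM} for the present state of that problem). This leads one to ask which orders can be excluded for almost every curve over $\F_q$.

For fixed $g>2$ and $q\to\infty$, the Lang--Weil estimate shows that almost all curves have trivial automorphism group (cf.\ \cite[\S 10.6]{KS}). We are concerned with the opposite case, in which $q$ is fixed and $g\to\infty$. Here Poonen \cite{Po} constructed a curve with trivial group in each genus $g>2$, and statistical results are known in explicitly parametrized families, such as smooth plane curves \cite{Ma}. For the family of all curves we know of no such result. The difficulty, pointed out in \cite{AEKWZ}, lies in the number $N(g)$ of curves of genus $g$ over $\F_q$. The heuristic of \cite{AEKWZ} predicts $N(g)=q^{(3+o(1))g}$, but the known bounds are only
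$$q^{2g}\ll N(g)\leq g^{O(g)}.$$
The lower bound comes from hyperelliptic curves, and the upper bound is due to de Jong and Katz \cite{dJK}.

Our main result is Theorem \ref{main}, in Section 2: for every $q$, the proportion of curves of genus $g$ with more than two geometric automorphisms is $O(q^{-g/100})$. The proof does not estimate $N(g)$. A curve with more than two automorphisms is, up to twist, a cover of a curve $Y$ of genus at most $(g+2)/3$. We show that every such $Y$ has exponentially more double covers of genus $g$ than covers of this kind, so the unknown number of curves $Y$ cancels.

In Section 3 we apply this to the existence of any nontrivial automorphism. Theorem \ref{hyp} states that almost all hyperbolic curves over $\F_q$ have trivial automorphism group. For projective curves alone, we do not prove that involutions are rare. Theorem \ref{proj} shows that they are rare along a sequence of genera unless hyperelliptic curves have positive density, and exponentially rare in all large genera if $N(g)$ has the predicted growth rate.

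Theorem \ref{main} resembles a theorem of Pendavingh and van der Pol \cite{PP} on matroids, where one involution is also left over. Among our tools, the positivity argument in Lemma \ref{dv} is that of Drinfeld--Vl\u adu\c t and Tsfasman \cite{DV,Ts}, and counting extensions along a central series is a standard device (cf.\ \cite{KM}). Here all estimates have to be uniform in the base curve, whose genus may be comparable to $g$.

\section{Curves with more than two automorphisms}

Fix $k=\F_q$, of characteristic $p$. Implied constants may depend on $q$, but never on a curve or its genus. A curve is smooth, projective and geometrically connected over $k$. We write $\Aut(X)$ for its automorphism group over $\kb$, and $\Aut_k(X)$ for the subgroup of elements defined over $k$. Let $\cC_g$ be a set of representatives for the $k$-isomorphism classes of curves of genus $g$, so that $N(g)=|\cC_g|$.

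\begin{teo}\label{main}
For every finite field $\F_q$ and $g\geq 2$,
$$\frac{|\{X\in\cC_g\colon |\Aut(X)|>2\}|}{N(g)}\ll q^{-g/100}.$$
\end{teo}

By \cite{St} we have $|\Aut(X)|\ll g^4$ for $g\geq2$. Since $k$ is finite, it follows that $|\Aut_k(Y)|\ll (h+1)^4$ for $Y\in\cC_h$ and all $h\geq 0$.

\subsection{Estimates for the base curve}

Let $Y\in\cC_h$, with function field $K$ and jacobian $J$. The letter $P$ denotes a closed point of $Y$, and $|P|=q^{\deg P}$. Let $A_r$ be the number of effective divisors of degree $r$. The zeta function of $Y$ is
$$Z(t)=\sum_{r\geq0}A_rt^r=\frac{L(t)}{(1-t)(1-qt)},\qquad L(t)=\prod_{i=1}^h(1-x_it+qt^2),$$
where $x_i=2\sqrt q\cos\theta_i$ and $0\leq\theta_i\leq\pi$. Thus
\begin{equation}\label{weil}
\nu_n:=|Y(\F_{q^n})|=q^n+1-2q^{n/2}\sum_{i}\cos n\theta_i .
\end{equation}
In particular, the number $\pi_d$ of closed points of degree $d$ satisfies
\begin{equation}\label{primes}
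\pi_d\geq \frac{q^d}{2d}\qquad\text{if $d$ is large and } h\leq d+1 .
\end{equation}

\begin{lema}\label{dv}
\begin{itemize}
\item[(i)] Fix a function $w\geq0$ on the prime powers with $w(x)=O(x^{-\sigma})$ for some $\sigma>1$, and fix $\lambda>\sup_x w(x)(\sqrt x-1)$. Then $\sum_Pw(|P|)\leq\lambda h+O(1)$.
\item[(ii)] For fixed $\theta$, the number of indices $i$ with $\theta_i=\theta$ is $o(h)$, uniformly in $Y$.
\end{itemize}
\end{lema}

\begin{proof}
The Fej\'er kernel $K_R(\theta)=1+2\sum_{0<n<R}(1-n/R)\cos n\theta$ is nonnegative, and $K_R(0)=R$. Summing it over the $\theta_i$ and using (\ref{weil}), we get
\begin{equation}\label{fejer}
\sum_{0<n<R}(1-n/R)\,\nu_nq^{-n/2}\leq h+O_R(1).
\end{equation}
Each $P$ contributes to $\nu_n$ whenever $\deg P$ divides $n$. So, given $M$ and $\varepsilon>0$, a large $R$ yields
$$\sum_{\deg P\leq M}\frac1{|P|^{1/2}-1}\leq(1+\varepsilon)h+O_R(1).$$
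By (\ref{weil}), the points of degree $>M$ contribute $O(1+hq^{-M/2})$ to $\sum_P w(|P|)$. Taking $M$ large and $\varepsilon$ small proves (i).

If $z$ indices have $\theta_i=\theta$, then
$$Rz\leq\sum_i\big(K_R(\theta_i-\theta)+K_R(\theta_i+\theta)\big)
\leq 2h+4\sum_{0<n<R}\Big(1-\frac nR\Big)\Big|\sum_i\cos n\theta_i\Big|.$$
By (\ref{weil}) and (\ref{fejer}) this is at most $4h+O_R(1)$. Since $R$ is arbitrary, (ii) follows.
\end{proof}

We will use the following three consequences:
\begin{equation}\label{three}
\sum_P|P|^{-3/2}\leq 0.15\,h+O(1),\qquad Z(q^{-2})\ll e^{0.14h},\qquad A_r\ll e^{0.3h}q^r .
\end{equation}
The first holds because $(\sqrt x-1)x^{-3/2}\leq 4/27$. The second holds because, for $x\geq2$,
$$-(\sqrt x-1)\log(1-x^{-2})\leq \frac1{(\sqrt x+1)(x+1)}<0.139.$$
For the third, note that $-(\sqrt x-1)\log(1-1/x)<0.297$ for all prime powers $x$: this is checked directly for $x\leq5$, and for $x\geq7$ the left side is at most $1/(\sqrt x+1)$. Hence $Z(q^{-1-\varepsilon})\ll_\varepsilon e^{0.298h}$ for every $\varepsilon>0$. If $r\leq 2h$, use $A_r\leq q^{r(1+\varepsilon)}Z(q^{-1-\varepsilon})$ with a small fixed $\varepsilon$. If $r>2h$, Riemann--Roch gives $A_r\leq 2q^{r-2h}A_{2h}$.

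In \cite[Theorem 7.1]{BSTTTZ} it is shown that $|J(k)[2]|\ll q^h$. We need an exponent strictly smaller than $1$.

\begin{lema}\label{tors}
One has $|J(k)[2]|\ll q^{0.99h}$.
\end{lema}

\begin{proof}
The trivial bounds, $4^h$ for odd $p$ and $2^h$ for $p=2$, suffice unless $q\in\{2,3\}$. In these two cases, let $F$ and $V$ be the Frobenius and Verschiebung of $J$. Put $\tau=F+V$ and let $B$ be the image of $\tau^3-\tau$. Since $\tau$ is semisimple, the characteristic polynomial of $F$ on $B$ is
$$Q(T)=\prod_{i\in I}(T^2-x_iT+q),\qquad I=\{i\colon x_i\neq0,\pm1\}.$$
Write $|B(k)[2]|=2^\rho$. By Lemma \ref{dv}(ii) we have $\dim J/B=o(h)$, and so $|J(k)[2]|\leq 2^{\rho+o(h)}$.

Take $c=0$ if $q=3$, and $c=\pm1$ if $q=2$. Then $T^2-cT+q$ has a root $\alpha\equiv1\pmod 2$ in $\Z_2[\zeta_3]$. Indeed, $\sqrt{-3}=1+2\zeta_3$ in the first case, and Hensel's lemma applies in the second. Choose a basis of $\varprojlim B(\kb)[2^n]$ whose first $\rho$ vectors reduce to a basis of $B(k)[2]$. In this basis, the first $\rho$ columns of $\alpha-F$ are divisible by $2$. The characteristic polynomial of $F$ on this module is $Q$ if $q=3$, and is the unit root factor of $Q$ in $\Z_2[T]$ if $q=2$. Therefore $2^\rho$ divides
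$$Q(\alpha)=\alpha^{|I|}\prod_{i\in I}(c-x_i).$$
Here $\alpha$ is a unit and the last product is a nonzero rational integer. Hence $2^\rho\leq\prod_{i\in I}|c-x_i|$.

Now $\sum_{i=1}^h x_i^2=2qh+q^2+1-\nu_2\leq 2qh+O(1)$. For $q=3$, the inequality $x^2\leq (3/e)e^{x^2/3}$ gives $4^\rho\ll(3e)^h$. For $q=2$, we use both values of $c$ and the inequality $|x^2-1|\leq e^{x^2/3}$, and get $4^\rho\ll e^{4h/3}$. Since $\sqrt{3e}<3^{0.99}$ and $e^{2/3}<2^{0.99}$, the lemma follows.
\end{proof}

\subsection{A lower bound from double covers}

\begin{lema}\label{lower}
For all large $g$,
$$\sum_{0\leq h\leq (g+2)/3}N(h)\,q^{2g-4h}\ll g^{10}N(g).$$
\end{lema}

\begin{proof}
Let $Y\in\cC_h$ with $h\leq(g+2)/3$, and put $d=g+1-2h$. Then $d\geq h-1$ and $d\geq(g-1)/3$. A separable quadratic extension of $K$ whose discriminant has degree $2d$ is the function field of a curve of genus $g$. We claim that there are $\gg q^{2d}/d^2$ such extensions. Put $T=|J(k)[2]|=|J(k)/2J(k)|$. By (\ref{primes}) and Lemma \ref{tors}, for large $g$ we have $2T\leq q^d/(2d)\leq\pi_d$.

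Assume that $p$ is odd. The closed points of degree $d$ fall into at most $T$ classes modulo $2J(k)$. By Cauchy--Schwarz, at least $(\pi_d^2/T-\pi_d)/2\geq\pi_d^2/(4T)$ unordered pairs $P\neq P'$ lie in a common class. For each such pair there are exactly $T$ divisor classes $[E]$ with $2E\sim P+P'$. If $\operatorname{div}f=P+P'-2E$, then $K(\sqrt f)$ has discriminant $P+P'$, and it determines $[E]$. We obtain at least $\pi_d^2/4$ extensions.

Assume that $p=2$, and let $\deg P=d$. The degree zero ray class group of modulus $2P$ is an extension of $J(k)$ by $(\mathcal O_P/\mathfrak m_P^2)^*/k^*$, so it contains an elementary abelian $2$-group of order $q^d$. It therefore has at least $q^d$ characters of order dividing $2$. Exactly $T$ of them are unramified. The others have conductor $2P$, because the multiplicative group of the residue field has odd order. Each extends to a character of order $2$ of the full ray class group, which is the product of its degree zero part and $\Z$. By class field theory we obtain at least $\pi_dq^d/2$ extensions. This proves the claim.

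A pair consisting of $Y$ and an extension giving a fixed $X\in\cC_g$ is determined by an involution in $\Aut_k(X)$ and a $k$-isomorphism of the quotient with $Y$. So each $X$ arises $O(g^8)$ times. Summing over $Y$ proves the lemma.
\end{proof}

\subsection{An upper bound for covers of higher degree}

Let $G$ be a finite group with a continuous action of $\Gal(\kb/k)$. By a \emph{$G$-cover} of $Y$ we mean a curve $X$ with a Galois equivariant embedding $G\hookrightarrow\Aut(X)$ and a $k$-isomorphism $X/G\simeq Y$.

\begin{lema}\label{upper}
Let $|G|=n=\ell^a\geq3$, with $\ell$ prime, and let $g\geq2$. The number of isomorphism classes of $G$-covers of genus $g$ of a curve $Y\in\cC_h$ is at most
$$n^{O(1)}\,q^{(2-1/80)g-4h}.$$
\end{lema}

\begin{proof}
The generic fibre of a $G$-cover is a $G$-torsor over $K$. So the cover is determined by a continuous cocycle $\Gal(K^{\rm sep}/K)\to G$, whose restriction to $\Gal(K^{\rm sep}/K\kb)$ is a homomorphism. Let $I_P^v$ be the upper ramification filtration of an inertia group at $P$, with $I_P^v=I_P$ for $-1<v\leq0$, and let $G_P^v$ be its image in $G$. Let $f_P$ be the least integer $f\geq0$ with $G_P^f=1$. We call $\ff=\sum f_PP$ the conductor of the cover.

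If $\ell\neq p$, then $f_P\leq1$. If $\ell=p$, then $f_P\neq1$, since a nontrivial character of $I_P$ of order $p$ is nontrivial on $I_P^1$. We split the proof into three steps.

\step{Step 1: Covers with a given conductor.}

Put $u=n$ if $\ell=p$ or $(q,n)=(2,3)$, and $u=n^2$ otherwise. We claim that the number of $G$-covers with conductor $\ff$ is at most
\begin{equation}\label{cond}
n\,u^h\prod_Pb_P(f_P),
\end{equation}
where $b_P(0)=1$ and the other nonzero values of $b_P$ are
$$b_P(1)=\begin{cases}2&\text{if }\ell\neq p,\ n=3,\\ n&\text{if }\ell\neq p,\ n\neq3,\end{cases}
\qquad b_P(f)=|P|^{a(1-1/p)f}\ \text{ if }\ell=p,\ f\geq2 .$$
This step is also valid for $n=2$.

Let $\cZ(G)$ be the set of cocycles that are trivial on $I_P^{f_P}$ for all $P$. Let $A$ be the $\ell$-torsion subgroup of the centre of $G$; it is nontrivial and Galois stable. Two elements of $\cZ(G)$ with the same image in $\cZ(G/A)$ differ by an element of $\cZ(A)$. Hence $|\cZ(G)|\leq|\cZ(A)|\,|\cZ(G/A)|$, and by induction it is enough to bound $|\cZ(A)|$ for elementary abelian $A$. We do so by restricting to the inertia groups.

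A cocycle trivial on all $I_P$ restricts to a Frobenius equivariant homomorphism $\pi_1(Y_{\kb})\to A$, and at most $|A|$ cocycles have the same restriction. There are at most $|A|^{2h}$ such homomorphisms, and at most $|A|^h$ if $\ell=p$. If $(q,n)=(2,3)$, they form an eigenspace of Frobenius on $H^1(Y_{\kb},\F_3)$ with eigenvalue $\pm1$. In this case Frobenius multiplies the cup product by $-1$, so the eigenspace is isotropic and has at most $3^h$ elements.

If $\ell\neq p$, there are $|A|$ homomorphisms $I_P\to A$. When $n=3$ and $f_P=1$, only the two nontrivial ones occur for covers of conductor $\ff$. If $\ell=p$ and $\varpi\in K$ is a uniformizer at $P$, Artin--Schreier theory gives
$$\Hom(I_P/I_P^f,A)=\bigoplus_{0<j<f,\ p\nmid j}(A\otimes_{\F_p}\kb)\,\varpi^{-j}.$$
There are at most $(1-1/p)f$ summands. The restriction of a cocycle is invariant under the Galois group of the residue field, which acts semilinearly on each summand. By Hilbert's Theorem 90, each summand has $|P|^{\dim A}$ invariant elements. Multiplying these bounds along the central series proves (\ref{cond}).

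\step{Step 2: The sum over conductors.}

Put $m=(g-1)/n-(h-1)$. The Riemann--Hurwitz formula, with Hilbert's formula for the different in the upper numbering \cite[Ch.\ IV]{Se}, reads
$$2m=\sum_P\deg P\int_{-1}^\infty\Big(1-\frac1{|G_P^v|}\Big)dv\ \geq\ \Big(1-\frac1\ell\Big)\deg\ff .$$
The inequality holds because $G_P^v\neq1$ for $-1<v\leq f_P-1$. In particular we may assume $m\geq0$. By (\ref{cond}), for every $\beta>0$ the number of covers of genus $g$ is at most
\begin{equation}\label{rankin}
n\,u^hq^{\beta m}\prod_PE_P,\qquad E_P=\sum_{f\geq0}b_P(f)\,|P|^{-\beta(1-1/\ell)f/2}.
\end{equation}
We take $\beta=\min(7n/4,\ 6+4\log_2n)$. Then $E_P\leq1+\kappa|P|^{-3/2}$, where $\kappa=2^{3/4}$ if $n=3\neq p$ and $\kappa=4$ otherwise. Indeed:
\begin{itemize}
\item If $n=3\neq p$, then $E_P=1+2|P|^{-7/4}$ and $|P|\geq2$.
\item If $\ell\neq p$ and $n\geq4$, then $E_P\leq1+n|P|^{-\beta/4}$, with $\beta\geq7$ and $n\,2^{3/2-\beta/4}\leq4$.
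\item If $\ell=p$, then $(1-1/p)(\beta/2-a)\geq3/4$. For $n=3$ this quantity is $13/12$, and for $n\geq4$ we have $\beta/2-\log_2n\geq3/2$. Hence $E_P\leq1+\sum_{f\geq2}|P|^{-3f/4}\leq1+4|P|^{-3/2}$.
\end{itemize}
By (\ref{three}), the bound (\ref{rankin}) is $\ll n\,\eta^hq^{\beta m}$, where $\eta=u\,e^{0.15\kappa}$.

\step{Step 3: Comparison of the exponents.}

Put $\gamma=2-1/80$. The following table shows that $\eta\leq q^{\gamma n-4}$ in all cases.
$$\begin{array}{|l|c|c|}\hline
\text{case}&\text{upper bound for }\eta&\text{lower bound for }q^{\gamma n-4}\\\hline
n=3,\ q=2&3.87&3.89\\
n=3,\ p=3&5.5&8.6\\
n=3,\ p\neq3,\ q\geq4&11.6&15\\
n=4,\ p=2&7.3&15\\
n=4,\ p\neq2&29.2&76\\
n\geq5&1.83\,n^2&2^{1.98n-4}\\\hline
\end{array}$$
Let $h'=\max(h-1,0)$ and $m'=(g-1)/n-h'$. Then $m'\geq0$, $h\leq h'+1$ and $m\leq m'+1$. Since $\beta\leq\gamma n$, we obtain
$$\eta^hq^{\beta m}\leq\eta\,q^\beta\,q^{(\gamma n-4)h'+\gamma nm'}=\eta\,q^\beta\,q^{\gamma(g-1)-4h'}.$$
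Finally $\eta\,q^\beta=n^{O(1)}$, because $\eta\leq2n^2$ and $\beta\leq6+4\log_2n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The next lemma reduces arbitrary automorphism groups to the covers just counted. For use in Section 3, we include a reduced effective divisor $D$ on $X$, defined over $k$ and possibly zero. We write $\Aut(X,D)$ for its stabilizer in $\Aut(X)$.

\begin{lema}\label{sylow}
Let $X$ have genus $g\geq2$ and assume that $|\Aut(X,D)|>2$. Then $(X,D)$ is one of the $O(g^4)$ twists of a pair $(X',D')$ with the following properties: $X'$ is a $G$-cover of a curve of genus $h\leq(g+2)/3$, the order of $G$ is a prime power $n$ with $3\leq n\ll g^4$, and $D'$ is stable under $G$. There are at most $\exp(O(\log^3g))$ possibilities for $G$ with its Galois action.
\end{lema}

\begin{proof}
The group $H=\Aut(X,D)$ has a Sylow subgroup $G$ of order $n\geq3$. Let $\phi$ be the semilinear automorphism of $X_{\kb}$ induced by the Frobenius element of $\Gal(\kb/k)$. It normalizes $H$. Since $H$ is finite, each $\sigma\phi$ with $\sigma\in H$ is a descent datum, and these give all the twists of $(X,D)$. So there are at most $|H|$ twists. By Sylow's theorem, some $\sigma\phi$ normalizes $G$. We take for $(X',D')$ the corresponding twist. The Riemann--Hurwitz formula gives $3(h-1)\leq g-1$ for the genus $h$ of $X'/G$.

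Counting power-commutator presentations shows that there are at most $\ell^{a^3}$ groups of order $n=\ell^a$. Each has at most $n^a$ automorphisms, and the Galois action is determined by one automorphism. This proves the last assertion.
\end{proof}

We apply Lemma \ref{sylow} with $D=0$, and then Lemma \ref{upper}. The number of $X\in\cC_g$ with $|\Aut(X)|>2$ is at most
$$\exp(O(\log^3g))\,q^{-g/80}\sum_{0\leq h\leq(g+2)/3}N(h)\,q^{2g-4h}.$$
By Lemma \ref{lower}, this is $\ll q^{-g/100}N(g)$, which proves Theorem \ref{main}.\hfill$\Box$

\begin{rem}
In \cite{AEKWZ}, a curve $X$ is given the weight $1/|\Aut_k(X)|$. Weighting changes a proportion by a factor $O(g^4)$, which the last step of the proof absorbs. So Theorem \ref{main} also holds for this measure.
\end{rem}

Since $|\Aut(X)|\ll g^4$, we also obtain a bound for all moments.

\begin{cor}
For every fixed $s>0$, the average of $|\Aut(X)|^s$ over $\cC_g$ is at most $2^s+o(1)$ as $g\to\infty$.
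\end{cor}

\section{Application to the triviality of the automorphism group}

A \emph{hyperbolic curve} over $k$ is a curve $U=X\setminus D$, where $X\in\cC_g$, $D$ is a reduced effective divisor (possibly zero), and
$$\chi(U):=2g-2+\deg D>0 .$$
Thus $-\chi(U)$ is the Euler characteristic of $U$, and its geometric automorphism group is $\Aut(X,D)$. Let $H(\chi)$ be the number of $k$-isomorphism classes of hyperbolic curves with $\chi(U)=\chi$. We put
$$\widetilde N(h)=N(h)\,q^{-2h},\qquad \mu(h)=\sum_{Y\in\cC_h}\frac1{|\Aut_k(Y)|}.$$
For $h\geq2$ and in every characteristic, the hyperelliptic curves contribute $q^{2h-1}$ to $\mu(h)$ (see \cite{Be}). Hence
\begin{equation}\label{mass}
\mu(h)\gg q^{2h},\qquad \mu(h)\gg N(h)/(h+1)^4 .
\end{equation}

\begin{prop}\label{sym}
The number of hyperbolic curves $U$ of genus $\geq2$ with $\chi(U)=\chi$ and nontrivial automorphism group is
$$\ll q^{\chi}\sum_{0\leq h\leq\chi/4+1}(0.9)^h\,\widetilde N(h).$$
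\end{prop}

\begin{proof}
First consider pairs with $|\Aut(X,D)|>2$, and apply Lemma \ref{sylow}. Given the cover $X'\to Y$, the divisor $D'$ is determined by its reduced image in $Y$, which has degree at most $\chi+2-2g$. By (\ref{three}) this leaves $O(e^{0.3h}q^{\chi-2g})$ choices. By Lemma \ref{upper}, a given $Y\in\cC_h$ accounts for
$$\ll e^{0.3h}q^{\chi-4h}\sum_{g\geq2}\exp(O(\log^3g))\,q^{-g/80}\ll(0.9)^hq^{\chi-2h}$$
pairs.

Now assume that $|\Aut(X,D)|=2$. Then the involution is defined over $k$; let $Y\in\cC_h$ be the quotient. The image of $D$ in $Y$ consists of a part $B_1$ of the branch locus, of degree $i$, and a divisor of degree $j$ disjoint from the branch locus. So $\deg D=i+2j$.

If $p$ is odd, write the branch divisor as $B_1+B_2$, with $\deg B_2=b$. Then $\chi=4h-4+b+2i+2j$. By (\ref{cond}), at most $2\cdot4^h$ double covers have a given branch divisor. Bounding $A_b$ by (\ref{three}), we see that $Y$ accounts for at most
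$$2\cdot4^h\sum_{i,j}A_iA_jA_b\ll4^he^{0.3h}q^{\chi-4h}Z(q^{-2})^2$$
pairs.

If $p=2$, the conductor equals the discriminant and has even multiplicities. So it has the form $2(B_1+B_2)$, with $B_2$ effective of degree $b$. Then $\chi=4h-4+2b+3i+2j$. By (\ref{cond}), at most $2\cdot2^hq^{i+b}$ double covers have this conductor. So $Y$ accounts for at most
$$2\cdot2^h\sum_{i,j}A_iA_jA_b\,q^{i+b}\ll2^he^{0.3h}q^{\chi-4h}Z(q^{-2})^2$$
pairs.

By (\ref{three}), both bounds are $\ll(e^{0.58}/2)^hq^{\chi-2h}$, and $e^{0.58}/2<0.9$. In every case $4h-4\leq\chi$. Summing over $Y$ proves the statement.
\end{proof}

\subsection{Hyperbolic curves}

\begin{teo}\label{hyp}
For every finite field $\F_q$, the proportion of hyperbolic curves $U$ over $\F_q$ with $\chi(U)=\chi$ whose geometric automorphism group is trivial tends to $1$ as $\chi\to\infty$.
\end{teo}

This time we compare the covers of $Y$ with the open subsets of $Y$ itself.

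\begin{lema}\label{reduced}
If $j$ is large and $h\leq j+1$, the number $R_j$ of reduced effective divisors of degree $j$ on $Y\in\cC_h$ satisfies $R_j\gg q^j/(h+1)$.
\end{lema}

\begin{proof}
We have
$$\sum_jR_jt^j=\frac{Z(t)}{Z(t^2)}=\frac{(1+t)(1-qt^2)L(t)}{(1-qt)L(t^2)} .$$
The only pole in the disc $|t|\leq q^{-1/2}$ is $t=1/q$. On its boundary, $|L(t)|\leq4^h$ and $|L(t^2)|\geq(1-q^{-1/2})^{2h}$. By Cauchy's formula,
$$R_j=(1-q^{-2})\frac{L(q^{-1})}{L(q^{-2})}\,q^j+O(47^hq^{j/2}).$$
From $\nu_n\geq0$ and (\ref{weil}) we get
\begin{align*}
\log\frac{L(q^{-1})}{L(q^{-2})}&=\sum_{n\geq1}\frac{(\nu_n-q^n-1)(q^{-n}-q^{-2n})}n\\
&\geq-2\sum_{n\geq1}\frac{\min(1,hq^{-n/2})}n\ \geq\ -2\log\log(h+3)-O(1).
\end{align*}
So the main term is $\gg q^j/(h+1)$. This proves the lemma when $j\geq C(h+1)$, for a suitable constant $C$. When $j<C(h+1)$, use $R_j\geq\pi_j$ and (\ref{primes}).
\end{proof}

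\begin{proof}[Proof of Theorem \ref{hyp}]
Let $\chi$ be large and $h\leq\chi/4+1$. Then $j=\chi+2-2h$ satisfies $j\geq\chi/2$ and $h\leq j+1$. Each $Y\in\cC_h$ is the compactification of at least $R_j/|\Aut_k(Y)|$ classes of hyperbolic curves with $\chi(U)=\chi$. By Lemma \ref{reduced},
$$H(\chi)\gg q^\chi\sum_{0\leq h\leq\chi/4+1}\frac{\mu(h)\,q^{-2h}}{h+1}.$$
The two inequalities (\ref{mass}) now give
$$H(\chi)\gg q^\chi\log\chi,\qquad H(\chi)\gg q^\chi\frac{\widetilde N(h)}{(h+1)^5}\quad\text{for all }h\leq\chi/4+1 .$$
There are $O(q^\chi)$ hyperbolic curves of genus $0$ or $1$ with $\chi(U)=\chi$. By Proposition \ref{sym}, the proportion with a nontrivial automorphism is therefore
$$\ll\frac1{\log\chi}+\sum_{h\geq0}(0.9)^h\min\Big((h+1)^5,\ \frac{\widetilde N(h)}{\log\chi}\Big).$$
This tends to $0$ by dominated convergence.
\end{proof}

\subsection{Projective curves}

Let $\epsilon(g)$ be the proportion of $X\in\cC_g$ with $\Aut(X)\neq1$.

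\begin{teo}\label{proj}
Let $\F_q$ be any finite field.
\begin{itemize}
\item[(i)] Either the proportion of hyperelliptic curves in $\cC_g$ is bounded away from $0$, or $\liminf_{g\to\infty}\epsilon(g)=0$.
\item[(ii)] If $N(g)=q^{(\delta+o(1))g}$ for some $\delta>2$, then $\epsilon(g)\leq q^{-(\delta/2-1+o(1))g}$.
\end{itemize}
\end{teo}

\begin{proof}
Proposition \ref{sym} with $\chi=2g-2$ gives
$$\epsilon(g)\ll\sum_{0\leq h\leq(g+1)/2}(0.9)^h\,\frac{\widetilde N(h)}{\widetilde N(g)},$$
and (ii) follows at once. If $\widetilde N$ is bounded, the first alternative in (i) holds, since there are at least $q^{2g-1}$ hyperelliptic curves of genus $g$. Otherwise, there are infinitely many $g$ with $\widetilde N(g)\geq\widetilde N(h)$ for all $h\leq g$, and $\widetilde N(g)\to\infty$ along them. Along this sequence the sum tends to $0$ by dominated convergence.
\end{proof}

\begin{rem}
The heuristic of \cite{AEKWZ} gives $\delta=3$, so it implies that almost all curves of genus $g$ over $\F_q$ have trivial automorphism group. In the other direction, $\epsilon(g)\geq q^{2g-1}/N(g)$. Hence one cannot prove that $\epsilon(g)\to0$ without answering the following question, which we leave open.
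\end{rem}

\begin{question}
For fixed $q$, does $N(g)/q^{2g}$ tend to infinity with $g$?
\end{question}

\end{document}
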